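\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hab}{\widehat{\Z[q]}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{qlift}{Theorem \ref{Lift}}
\newtheorem*{qfib}{Theorem \ref{Fibred}}

\title{Integrality of the loop expansion and the\\
Gukov--Manolescu series of fibred knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every knot and every simple Lie algebra, the loop expansion of the
quantum invariants is shown to be one Taylor series of a function that has
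an integral expansion of the same kind at each root of unity. If the knot is
fibred, the expansion sums to a power series whose coefficients are integer
Laurent polynomials in $q$, and this series is a graded trace of the
monodromy. The first result gives the lift conjectured by Garoufalidis and
Wheeler. The second proves the resummation conjecture of Gukov and Manolescu
for all fibred knots, in all ranks.
\end{abstract}

\section*{Introduction}

The Kontsevich integral $Z(K)$ of a knot has rational coefficients, but it
contains integral invariants. Let $\g$ be a simple Lie algebra and $\lambda$
a dominant weight. The corresponding weight system takes $Z(K)$ to the
quantum invariant $J_\lambda(K)$ evaluated at $q=e^h$, and Le \cite{Le}
proved that $J_\lambda(K)\in\Z[q^{\pm1}]$. Willerton \cite{Willerton} read
the substitution $q\mapsto e^h$ as a Chern character. He asked whether the
quantum invariants have a $K$-theoretic meaning, pointing to the description
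of the Alexander polynomial $A_K$ as a torsion.

Le's theorem concerns one colour at a time, whereas the Kontsevich integral
sees all colours together. With the colour replaced by a variable
$t=q^{-\lambda}$, it gives the \emph{loop expansion}
\[
 J_\lambda(K)=\sum_{k\ge0} j_k(t)\,(q-1)^k,\qquad
 j_0(t)=\prod_{\alpha>0}A_K(t^\alpha)^{-1},
\]
in which the $j_k$ are rational functions \cite{BG,Rozansky,GK}. The first
term is a torsion. For a fibred knot it is, up to a monomial, the graded
trace of the monodromy on a symmetric algebra. The theme of this paper is
that the whole expansion is a graded trace of the same sort (see
Table~\ref{Table}), and that this makes it integral for all colours at once.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|}\hline
\textsc{Alexander polynomial}&\textsc{Loop expansion}\\ \hline\hline
\multicolumn{2}{|c|}{Graded algebra}\\ \hline
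polynomials in the positive roots&quantized coordinate ring $B$\\ \hline
\multicolumn{2}{|c|}{Trace of a braid}\\ \hline
Burau matrix&$R$-matrix on $B\otimes B$\\ \hline
\multicolumn{2}{|c|}{Trace of a monodromy}\\ \hline
coefficients in $\Z$&coefficients in $\Z[q^{\pm1}]$\\ \hline
\end{tabular}
\caption{The first term of the loop expansion compared with the whole.}
\label{Table}
\end{table}

There are two statements. The first holds for every knot. Let $\Hab$ be
Habiro's ring, whose elements have Taylor series at all roots of unity. For
a root of unity $\zeta$, let $m_\alpha$ be the order of
$\zeta^{(\alpha,\alpha)/2}$, and put
$A_\zeta(t)=\prod_{\alpha>0}A_K(t^{m_\alpha\alpha})$.

\begin{qlift}
There is a unique $J_K\in\Hab[[t-1]]$ with the following properties for
every root of unity $\zeta$. Its Taylor series at $q=\zeta$ has coefficients
in $\Z[\zeta][t^{\pm1},A_\zeta^{-1}]$, and substituting $t=q^{-\lambda}$
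in this series gives the Taylor series of $J_\lambda(K)$.
\end{qlift}

For $\mathfrak{sl}_2$ the element $J_K$ is due to Habiro \cite{HabiroWRT},
its expansion at $1$ to Rozansky \cite{Rozansky}, and its values at roots of
unity to Willetts \cite{Willetts}. Its expansions at all roots of unity were
obtained recently by Garoufalidis and Wheeler, who conjectured that such a
lift exists for every $\g$ \cite[Conjecture~1.11]{GW}. They describe the lift
as a collection of series that glue $p$-adically; here the gluing is
Corollary~\ref{Gluing}. In higher rank, integrality of universal invariants
in cyclotomic completions was studied by Habiro and Le \cite{HL}.

The second statement concerns summing the expansion. Expand each $j_k$ about
$t=0$ and collect powers of $t$. The coefficients are then formal series in
$q-1$, with no evident reason to converge. Gukov and Manolescu \cite{GM}
conjectured, for $\mathfrak{sl}_2$, that they come from integer $q$-series.
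For the figure-eight knot, for example, they found
\[
 -x\bigl(1+3x+(q^{-1}+6+q)x^2+\cdots\bigr),\qquad x=t/q,
\]
in the present normalization. Park extended the conjecture to all $\g$
\cite{ParkRank}. For $\mathfrak{sl}_2$ he proved it for closures of
homogeneous braids, and he predicted Laurent polynomial coefficients for all
fibred knots \cite{ParkInv}. This has been checked for fibred knots of up to
twelve crossings \cite{OSSS}, and a dynamical formula has been proposed
\cite{ParkFlow}.

\begin{qfib}
Let $K$ be a fibred knot of genus $g$, and let $\g$ be any simple Lie
algebra. There is a series
\[
 F_K=\pm q^a\,t^{2g\rho}\Bigl(1+\sum_{0\ne\mu\in Q_+}f_\mu(q)\,t^\mu\Bigr),
 \qquad a\in\Z,\quad f_\mu\in\Z[q^{\pm1}],
\]
whose Taylor series at each root of unity is that of $J_K$, expanded about
$t=0$. In particular its Taylor series at $q=1$ is the loop expansion.
\end{qfib}

In Willerton's language, every coefficient of the loop expansion of a fibred
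knot is the Chern character of an integral class. The proof exhibits that
class as a trace of the monodromy. I do not prove the Gukov--Manolescu
conjecture for non-fibred knots, nor a converse to Theorem~\ref{Fibred}.
Both theorems are on the level of Lie algebras, and make no claim about
integrality of diagrams.

The first theorem is proved by showing that near a root of unity the
$R$-matrix is a differential operator over a central polynomial ring, on
which it acts to first order by the Burau matrix. This extends the method of
Rozansky \cite{Rozansky}; see also \cite{HuynhLe}. For the second theorem,
the value of $J_K$ at a $p$th root of unity is written as a trace in a
non-semisimple field theory, as Frohman and Nicas \cite{FN} did for the
Alexander polynomial. For a Drinfeld double the mapping class group acts by
formulae that do not involve $p$. This phenomenon appears in \cite{MV} and,
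in homological form for $\mathfrak{sl}_2$, in \cite{DM}. Finally $p$ is sent
to infinity, in the manner of Ohtsuki \cite{Ohtsuki}.

\paragraph{Notation}
The simple roots of $\g$ are $\alpha_i$, the root lattice is $Q$, its
positive cone is $Q_+$, and $\rho$ is half the sum of the positive roots.
Short roots have $(\alpha,\alpha)=2$, and $d_\alpha=(\alpha,\alpha)/2$. For
$\mu=\sum\mu_i\alpha_i$ put $t^\mu=\prod t_i^{\mu_i}$; the height of $\mu$ is
$\sum\mu_i$. The substitution $t=q^{-\lambda}$ means
$t^\mu=q^{-(\lambda,\mu)}$. The invariant $J_\lambda$ is taken with zero
framing and is $1$ on the unknot, and a positive crossing acts on a pair of
highest weight vectors by $q^{(\lambda,\lambda)/2}$. The polynomial $A_K$ is
symmetric with $A_K(1)=1$. Habiro's ring is
$\Hab=\varprojlim\Z[q]/(q;q)_N$, where $(q;q)_N=(1-q)\cdots(1-q^N)$. The
Taylor map $\Hab\to\Z[[q-1]]$ is injective \cite{HabiroRing}. Sums in
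Sweedler notation are implicit.

\section{The Burau matrix v.\ the $R$-matrix}\label{Braids}

In this section the invariants $J_\lambda(K)$ are written as specializations
of one graded trace, defined over the integers.

\subsection{An integral Borel algebra}

Define a bilinear form on $Q$ by letting $\langle\alpha_i,\alpha_j\rangle$ be
$(\alpha_i,\alpha_j)$, $d_{\alpha_i}$ or $0$ according as $i<j$, $i=j$ or
$i>j$. Then $\langle\mu,\nu\rangle+\langle\nu,\mu\rangle=(\mu,\nu)$, and
\begin{equation}\label{Divides}
 d_{\alpha_i}\text{ divides }\langle\alpha_i,\mu\rangle\text{ and }
 \langle\mu,\alpha_i\rangle\text{ for all }\mu\in Q.
\end{equation}
Give $Q$-graded modules the braiding
$a\otimes b\mapsto q^{\langle|a|,|b|\rangle}b\otimes a$, where $|a|$ is the
degree. The usual bicharacter is $q^{(\mu,\nu)/2}$. Two bicharacters of a
lattice that agree on the diagonal give equivalent braided categories, by a
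functor that only rescales homogeneous tensors. This is Reshetikhin's
\emph{twisting} \cite{Reshetikhin}. The asymmetric choice removes $q^{1/2}$,
and also some signs at roots of unity.

Let $\mathfrak B$ be the Nichols algebra over $\Q(q)$ on primitive generators
$X_i$ of degree $\alpha_i$. It is a twist of Lusztig's algebra $\mathbf f$
\cite{Lusztig}. So is its graded dual, which is generated by the dual
elements $E_i$. Let $U$ be the $\Z[q^{\pm1}]$-subalgebra of the dual
generated by the divided powers $E_i^{(n)}$, normalized so that
$\Delta E_i^{(n)}=\sum_jE_i^{(j)}\otimes E_i^{(n-j)}$. After adjoining
$q^{1/2}$ it is a twist of Lusztig's integral form. Its graded pieces are
therefore finitely generated projective modules, with Hilbert series
$\prod_{\alpha>0}(1-x^\alpha)^{-1}$.

Let $B\subset\mathfrak B$ be the lattice dual to $U$. It is a connected
graded braided Hopf algebra over $\Z[q^{\pm1}]$. Write $b^1\otimes b^2$ for
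its coproduct and $S$ for its antipode. Adjoining group-like elements
$L_\mu$, for $\mu\in Q$, gives an ordinary Hopf algebra $H=B\rtimes Q$ with
\[
 L_\mu bL_\mu^{-1}=q^{\langle\mu,|b|\rangle}b,\qquad
 \Delta_H(b)=b^1L_{|b^2|}\otimes b^2,\qquad S_H(b)=L_{-|b|}S(b).
\]
Checking on the $X_i$ shows that $S_H^2(b)=q^{-(\rho,|b|)}b$.

\subsection{The trace of a braid}

Extend scalars by the $t_i^{\pm1}$. Let $M=Bw$ be the $H$-module induced from
$L_\mu w=t^\mu w$. It is a Yetter--Drinfeld module with coaction
$hw\mapsto h_1S_H(h_3)\otimes h_2w$. It therefore has the braiding
$c(m\otimes m')=m_{-1}m'\otimes m_0$, whose inverse is
$m'\otimes m\mapsto m_0\otimes S_H^{-1}(m_{-1})m'$. Identifying $M$ with $B$
gives
\begin{equation}\label{Rmatrix}
 c(b\otimes a)=t^{|b^2|+|b^3|}\,q^{\langle|b^2|,\,|b^3|+|a|\rangle}\;
 b^1S(b^3)\,a\otimes b^2,
\end{equation}
which is an $R$-matrix of the type considered in \cite{GaKa}.

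Call a map between tensor powers of $B$ \emph{elementary} if it is one of
the following:
\begin{itemize}
\item a permutation of the factors;
\item the product, coproduct, unit, counit or $S^{\pm1}$, applied to some of
the factors;
\item multiplication of $a_1\otimes\dots\otimes a_n$ by $t^{\pm|a_i|}$ or by
$q^{\pm\langle|a_i|,|a_j|\rangle}$.
\end{itemize}
Both $c$ and $c^{-1}$ are composites of elementary maps.

Let $K$ be the closure of a braid $\beta$ with $n$ strands and writhe $e$.
Put $r=e-n+1$, which is even because $K$ is a knot. The braid acts on
$B^{\otimes n}$ through $c$. Define $T$ on $B^{\otimes(n-1)}$ by
$T(y)=(\epsilon\otimes\mathrm{id})\beta(1\otimes y)$. Let $T_\mu$ be its
restriction to total degree $\mu$, and set
\[
 \Phi(x)=\sum_{\mu\in Q_+}x^\mu\tr T_\mu\ \in\ \Z[q^{\pm1},t^{\pm1}][[x]].
\]

\begin{prop}\label{Colour}
If $t=q^{-\lambda}$ with $\lambda$ dominant, then $\Phi$ is a polynomial in
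$x$, and $t^{r\rho}\,\Phi(q^{-\rho})=J_\lambda(K)$.
\end{prop}

\begin{proof}
Work over a field of fractions. By the Drinfeld double construction, highest
weight modules of $U_q(\g)$ are Yetter--Drinfeld modules over the lower Borel
subalgebra, with the same braiding. Give $w$ a degree $\omega$ independent
of $Q$. Our bicharacter extends to $Q\oplus\Z\omega$ by taking the values
$t^\mu$, $1$, $1$ on $(\mu,\omega)$, $(\omega,\mu)$, $(\omega,\omega)$. On
the diagonal it agrees with the bicharacter of the Verma module of highest
weight $\lambda$, once the value of the latter on $(\omega,\omega)$ is
replaced by $1$. So $M$ is a twist of this Verma module, and $c$ is a twist
of $q^{-(\lambda,\lambda)/2}$ times its braiding. Twisting conjugates the
action of $\beta$ by a diagonal matrix, so it does not affect $\Phi$.

Let $M'$ be the maximal proper submodule. Choose a homogeneous basis of $M$
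containing $w$ and a basis of $M'$. For a basis tensor of $M^{\otimes n}$,
let $I$ be the set of positions whose factor lies in $M'$. By naturality of
the braiding, the diagonal entry of $\beta$ at this tensor vanishes unless
the permutation of $\beta$ preserves $I$. This permutation is an $n$-cycle
and our first factor is $w$, so $I$ must be empty. Hence $\Phi$ may be
computed in the finite-dimensional module $M/M'$.

The pivotal element acts on the degree $\mu$ part of $M/M'$ by
$q^{(\lambda-\mu,\rho)}$, and the twist acts by
$q^{(\lambda,\lambda+2\rho)/2}$. Taking the quantum trace over the last
$n-1$ strands and correcting the framing gives
$q^{(n-1-e)(\lambda,\rho)}\Phi(q^{-\rho})$, as claimed.
\end{proof}

On a primitive element $z$ of degree $\mu$, formula \eqref{Rmatrix} gives
\begin{equation}\label{Burau}
 z\otimes1\mapsto(1-s)\,z\otimes1+s\,(1\otimes z),\qquad
 1\otimes z\mapsto z\otimes1,\qquad s=t^\mu.
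\end{equation}
This is the unreduced Burau representation. Let $\mathsf b(s)$ be the Burau
matrix of $\beta$ with its first row and column deleted. Then $\mathsf b(1)$
is nilpotent, and the classical formula for the Alexander polynomial reads
\begin{equation}\label{Alexander}
 \det\bigl(1-\mathsf b(s)\bigr)=s^{r/2}A_K(s).
\end{equation}

\section{Integrality at roots of unity}\label{Roots}

Here it is shown that $\Phi$ is a rational function of $x$ to every order at
every root of unity. This allows the substitution $x=q^{-\rho}$ to be made
with $t$ left free. Fix a root of unity $\zeta$, and let $U_\zeta$ and
$B_\zeta$ be the complex algebras obtained by setting $q=\zeta$.

\subsection{A central subalgebra}

Write $m_i=m_{\alpha_i}$. By \eqref{Divides}, the bicharacter
$\zeta^{\langle\mu,\nu\rangle}$ is $1$ whenever either argument lies in the
span of the $m_i\alpha_i$. After twisting, Lusztig's quantum Frobenius map
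therefore takes the following form.

\begin{theorem}[Lusztig {\cite[Chapter 35]{Lusztig}}; see \cite{Lentner} for
the small orders]
There is a surjection of graded Hopf algebras
$\mathrm{Fr}\colon U_\zeta\to U(\mathfrak n_\zeta)$. Here
$\mathfrak n_\zeta$ is a Lie algebra generated by elements $e_i$ of degree
$m_i\alpha_i$, with one basis element of degree $m_\alpha\alpha$ for each
$\alpha>0$. The map sends $E_i^{(jm_i)}$ to $e_i^j/j!$ and kills the other
divided powers.
\end{theorem}

Dualizing gives a Hopf subalgebra $\cO\subset B_\zeta$. It is a polynomial
ring on generators of degrees $m_\alpha\alpha$.

\begin{lemma}
The subalgebra $\cO$ is central, and $B_\zeta$ is a free $\cO$-module of
finite rank.
\end{lemma}

\begin{proof}
The braiding between $U(\mathfrak n_\zeta)$ and $U_\zeta$ is trivial. So
$(\mathrm{Fr}\otimes1)\Delta$ and the flip of $(1\otimes\mathrm{Fr})\Delta$
are both algebra maps to the ordinary tensor product. They agree on divided
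powers, hence everywhere, and this is the dual of centrality. Freeness is
the Milnor--Moore theorem for a connected module coalgebra
\cite[Theorem 4.4]{MM}. A basis has Hilbert series
$\prod(1-x^{m_\alpha\alpha})/(1-x^\alpha)$, which is a polynomial.
\end{proof}

Let $\bar B=B_\zeta/\cO^+B_\zeta$, where $\cO^+$ is the augmentation ideal.
This is a finite-dimensional braided Hopf algebra. Its top degree is
$2\sigma$, where $\sigma=\frac12\sum_{\alpha>0}(m_\alpha-1)\alpha$, and it
has dimension one in that degree. Repeating Section~\ref{Braids} with
$\bar B$ gives a polynomial $\bar\Phi(x)$. Set
\[
 \bar J_\zeta(t)=t^{-r\sigma}\,\bar\Phi(\zeta^{-\rho}).
\]
This is the knot polynomial of the small quantum group with generic highest
weight. For $\mathfrak{sl}_2$ it is the invariant of \cite{ADO}.

\subsection{Differential operators and their traces}

Fix $k\ge1$ and work over $\Bbbk=\C[t^{\pm1}][\varepsilon]/\varepsilon^k$,
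with $q=\zeta+\varepsilon$. Let $f\colon P\to P'$ be a homomorphism of
polynomial rings over $\Bbbk$, each in finitely many variables. For a linear
map $Y$ from a $P$-module to a $P'$-module, put $[Y,z]=Yz-f(z)Y$. Call $Y$
\emph{differential along $f$} if all sufficiently long iterated brackets
with elements of $P$ vanish. Composites and tensor products of differential
maps are differential, along the composites and tensor products of the
homomorphisms. If $[Y,z]$ is differential for each generator $z$, then so
is $Y$.

At $q=\zeta$ each elementary map restricts to a homomorphism $f$ between
tensor powers of $\cO$, and is semilinear over $f$. This holds because $\cO$
is central and braids trivially with everything.

\begin{lemma}\label{Differential}
There is a structure of graded free $\cO\otimes\Bbbk$-module on
$B\otimes\Bbbk$, reducing to the natural one modulo $\varepsilon$, for which
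each elementary map is differential along its homomorphism $f$.
\end{lemma}

\begin{proof}
Choose homogeneous lifts $\tilde z_1,\dots,\tilde z_d$ of the generators
$z_i$ of $\cO$, and homogeneous lifts $b_j$ of an $\cO$-basis of $B_\zeta$.
The elements $\tilde z_1^{n_1}\cdots\tilde z_d^{n_d}b_j$ form a basis. Let
$z_i$ act by raising $n_i$ by one. This identifies $B\otimes\Bbbk$ with
$B_\zeta\otimes\Bbbk$, and a map is differential exactly when each of its
coefficients in $\varepsilon$ is.

Permutations, the unit, the counit and $t^{\pm|a_i|}$ are semilinear. The
operator $q^{\pm\langle|a_i|,|a_j|\rangle}$ is the product of the
$\cO$-linear operator $\zeta^{\pm\langle|a_i|,|a_j|\rangle}$ with a
polynomial in the degree operators, and these have order one.

For the product, consider more generally the linear maps
\[
 \Psi\colon\Bbbk[y_1,\dots,y_l]\to B\otimes\Bbbk,\qquad
 y^n\mapsto a_0\tilde z_{i_1}^{n_1}a_1\cdots\tilde z_{i_l}^{n_l}a_l,
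\]
for fixed elements $a_j$ and indices $i_j$. On each summand
$\cO b_j\otimes\cO b_{j'}$ the product is such a map. So it is enough to show
that every $\Psi$ is differential along $y_j\mapsto z_{i_j}$. With
$\ad(a)=a\tilde z-\tilde za$ we have
\[
 a\,\tilde z^n=\sum_{j<k}\binom nj\tilde z^{\,n-j}\ad^j(a),
\]
where $\ad^j(a)$ is divisible by $\varepsilon^j$. This moves a fixed element
past a variable power. Applied twice, it moves one variable power past
another. Each move changes $\Psi$ by a finite sum of maps
$\varepsilon\Psi'\partial$, where $\Psi'$ is of the same kind and $\partial$
is a differential operator in $y$ with constant coefficients. Move all the
variable powers to the left, expand $a_0\cdots a_l$ in the basis, and put all
the $\tilde z_i$ in order. The resulting map is semilinear. Descending
induction on $j$ now shows that every $\varepsilon^j\Psi$ is differential.

It follows that left multiplication by $\tilde z_i$ is $z_i+\varepsilon Y$
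with $Y$ differential. Likewise, left multiplication by $\Delta\tilde z_i$ in
the braided tensor square is $f(z_i)+\varepsilon Y'$ with $Y'$ differential.
Since $\Delta$ is multiplicative,
\[
 [\Delta,z_i]=\varepsilon\,(Y'\Delta-\Delta Y).
\]
By induction on $j$, the coefficient of $\varepsilon^j$ in $\Delta$ is
differential. The same argument applies to $S^{\pm1}$. These maps carry left
multiplication by $\tilde z_i$ to right multiplication by
$S^{\pm1}\tilde z_i$, composed with a differential braiding factor that is
$1$ modulo $\varepsilon$.
\end{proof}

For a degree-preserving operator $Y$ write $\Tr Y=\sum_\mu x^\mu\tr Y_\mu$.
Put $\Tr Y=0$ if $Y$ is homogeneous of non-zero degree.

\begin{lemma}\label{Trace}
Let $P=\Bbbk[z_1,\dots,z_d]$ with each $|z_i|\in Q_+\setminus\{0\}$, and let
$V$ be a $Q_+$-graded free $P$-module of finite rank. Let $Y\colon V\to V$
preserve degrees and be differential along a graded endomorphism $f$. Let
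$f_1$ be the linear part of $f$, and put $\delta(x)=\det(1-x^{\deg}f_1)$,
computed on the span of the $z_i$. Then $\delta^m\Tr Y$ is a polynomial in
$x$ for some $m$. If $Y$ is semilinear, then $\delta\Tr Y$ is the graded
trace of $Y$ on $V/P^+V$.
\end{lemma}

\begin{proof}
Passing to diagonal matrix entries reduces both claims to $V=P$. Then $Y$ is
a finite sum $\sum_jp_j\,f\,\partial^j$ with $p_j\in P$. Write
$f(z)=f_1(z)+f_2(z)$, where $f_2$ has no terms of order less than two, and
extend $f_1$ to a homomorphism. Taylor's formula gives
$f=\sum_i\frac1{i!}f_2(z)^i f_1\partial^i$. The term of $Y$ indexed by $i$
and $j$ raises the order of every monomial if $|i|>|j|$, and then it has no
trace. So $\Tr Y$ is a finite combination of the series
$\Tr(z^af_1\partial^b)$ with $|a|=|b|$.

For $b=0$ this series is $\Tr f_1=1/\delta$, which also proves the last
claim. In general, cyclicity of the trace gives, for any monomial $p$,
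\[
 \Tr(z_ip\,f_1\partial^b)=x^{|z_i|}\Bigl(\Tr\bigl(f_1(z_i)p\,f_1\partial^b\bigr)
 +\Tr\bigl(p\,f_1[\partial^b,z_i]\bigr)\Bigr).
\]
As $i$ varies, this is a linear system of determinant $\delta$ for the left
hand sides. Its inhomogeneous terms involve fewer derivatives. Induction on
$|b|$ completes the proof.
\end{proof}

\subsection{The lift}

Since $A_\zeta(1)=1$, the ring $\Z[\zeta][t^{\pm1},A_\zeta^{-1}]$ is a
subring of $\Z[\zeta][[t-1]]$. Also $A_\zeta(\zeta^{-\lambda})=1$, because
$d_\alpha$ divides $(\lambda,\alpha)$. So the substitution in the next
theorem makes sense.

\begin{theorem}\label{Lift}
There is a unique $J_K\in\Hab[[t-1]]$ with the following properties for
every root of unity $\zeta$. Its Taylor series at $q=\zeta$ has coefficients
in $\Z[\zeta][t^{\pm1},A_\zeta^{-1}]$, and substituting $t=q^{-\lambda}$
in this series gives the Taylor series of $J_\lambda(K)$. Moreover
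\begin{equation}\label{Value}
 J_K(t,\zeta)=\bar J_\zeta(t)/A_\zeta(t).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{Differential}, $T$ is differential along an endomorphism of
$\cO^{\otimes(n-1)}$. The generators of $\cO$ are primitive modulo
decomposables, so the linear part of this endomorphism is given by
\eqref{Burau}. Lemma~\ref{Trace} therefore applies with
\[
 \delta_\zeta(x)=\prod_{\alpha>0}
 \det\bigl(1-x^{m_\alpha\alpha}\,\mathsf b(t^{m_\alpha\alpha})\bigr)
 \in\Z[t^{\pm1}][x].
\]
So for each $k$ there is an $m$ such that
\begin{equation}\label{Rational}
 \delta_\zeta^m\,\Phi\equiv\Pi\pmod{(q-\zeta)^k},
\end{equation}
with $\Pi$ a polynomial in $x$. Its coefficients may be taken in
$\Z[\zeta][q^{\pm1},t^{\pm1}]$, because those of the left side lie there.

An integer Laurent polynomial that vanishes to order $N$ at each root of
unity of order at most $N$ is divisible by $(q;q)_N$. Hence, modulo
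$(q;q)_N$, the series $\Phi$ becomes a polynomial after multiplication by a
product of the $\delta_\zeta$. Each $\delta_\zeta$ equals $1$ at $t=1$,
because $\mathsf b(1)$ is nilpotent. It therefore has a polynomial inverse
modulo any power of the ideal $(t-1)$. So $\Phi$ is a polynomial in $x$
modulo $(q;q)_N$ and any such power. This means that
\[
 J_K=t^{r\rho}\sum_{\mu\in Q_+}q^{-(\rho,\mu)}\tr T_\mu
\]
converges in $\Hab[[t-1]]$.

By \eqref{Rational} we have
$J_K\equiv t^{r\rho}\,\Pi(q^{-\rho})/\delta_\zeta(q^{-\rho})^m$ modulo
$(q-\zeta)^k$. Since $\zeta^{m_\alpha(\rho,\alpha)}=1$, formula
\eqref{Alexander} gives
$\delta_\zeta(\zeta^{-\rho})=t^{r(\rho+\sigma)}A_\zeta(t)$. This proves the
first property. For the second, substitute $t=q^{-\lambda}$ and then
$x=q^{-\rho}$ in \eqref{Rational}, and use Proposition~\ref{Colour}. At
$q=\zeta$ the map $T$ is semilinear, so $\Phi=\bar\Phi/\delta_\zeta$ by
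Lemma~\ref{Trace}. This gives \eqref{Value}.

A series in $\Z[[t-1,q-1]]$ that vanishes under every substitution
$t=q^{-\lambda}$ is zero. Indeed, its lowest homogeneous part gives a
polynomial in $\lambda$ that vanishes on all dominant weights. Uniqueness
now follows from the injectivity of $\Hab\to\Z[[q-1]]$.
\end{proof}

By uniqueness, $J_K$ depends only on the invariants $J_\lambda(K)$.

\begin{cor}
The Kontsevich integral of $K$ determines $\bar J_\zeta$, for every simple
Lie algebra and every root of unity.
\end{cor}

\begin{cor}\label{Gluing}
Suppose that the order of $\zeta'/\zeta$ is a power of a prime $p$, and let
$R=\Z[\zeta,\zeta'][q]/(p^k,(q-\zeta')^k)$. The Taylor series of $J_K$ at
$\zeta$ and at $\zeta'$ have the same image in
$R[t^{\pm1},A_\zeta^{-1},A_{\zeta'}^{-1}]$.
\end{cor}

\begin{proof}
Both $q-\zeta$ and $q-\zeta'$ are nilpotent in $R$, so both images are
defined. The ring in question embeds in $R[[t-1]]$, where both become the
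image of $J_K$.
\end{proof}

\section{The invariant of a fibred knot as a trace}\label{Monodromy}

In this section $H$ is a finite-dimensional complex Hopf algebra, with
antipode $S$. The invariant that its double assigns to a fibred knot will be
written as a trace, by a formula that is the same for every $H$.

Let $\Lambda\in H$ and $\ell\in H^*$ be left integrals with
$\ell(\Lambda)=1$, so that $h\Lambda=\epsilon(h)\Lambda$ and
$h_1\ell(h_2)=\ell(h)1$. For a character $\theta$ of $H$, put
$\tau_\theta(h)=\theta(h_1)\,h_2\,\theta(Sh_3)$. Call $H$ \emph{balanced} if
it comes with a group-like element $\gamma$ and a character $\chi$ such that
\[
 \ell(h_1)h_2=\ell(h)\gamma^{-2},\qquad \Lambda h=\chi^{-2}(h)\Lambda,\qquad
 S^2(h)=\gamma\,\tau_\chi(h)\,\gamma^{-1}.
\]
Let $D$ be the Drinfeld double of $H$. Its modules are the Yetter--Drinfeld
modules over $H$, with $f\in H^*$ acting by $m\mapsto f(m_{-1})m_0$. The
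double is factorizable. If $H$ is balanced then $D$ is ribbon \cite{KR}. The
pivotal element is $G=\gamma\chi$ and the ribbon element is $v=G^{-1}u$,
where $u$ is the Drinfeld element.

Consider compact connected oriented surfaces with one boundary circle,
possibly carrying framed points labelled by $D$-modules. Cobordisms between
them, which are products along the boundary circle and contain labelled
framed tangles, form a ribbon category. In this category a labelled ribbon
graph in a cube is evaluated as follows. A tube round each strand labelled
$\Sigma$ is replaced by $\Sigma\times[0,1]$, and each coupon is replaced by
its cobordism.

\begin{theorem}[Lyubashenko, Kerler \cite{Lyubashenko,KL}]\label{TQFT}
Let $D$ be a factorizable ribbon Hopf algebra, and let $\ell_D\in D^*$ be a
left integral with $\ell_D(v)\ell_D(v^{-1})=1$. There is a ribbon functor
from this category to $D$-modules, defined up to powers of $\ell_D(v)$ that
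do not depend on the labels. On tangles in a cube it is the
Reshetikhin--Turaev functor. It sends the surface of genus $g$ to
$D^{\otimes g}$, with the adjoint action on each factor. The Lickorish
generators of the mapping class group and their inverses act on one factor,
or on two adjacent factors, by the maps
\begin{equation}\label{Twists}
 x\mapsto v^{\pm1}x,\qquad x\mapsto x_1\,\ell_D(v^{\pm1}x_2),\qquad
 x\otimes x'\mapsto xS\bigl((v^{\pm1})_1\bigr)\otimes(v^{\pm1})_2\,x'.
\end{equation}
\end{theorem}

Recent accounts are \cite{BD} for the functor, \cite{DGGPR} for labelled
tangles, and \cite{DM} for the twists. There the middle map is written with
the coproduct on $v^{\pm1}$; the two forms agree by the first identity in
\eqref{Integrals} below.

A \emph{word} will mean a formula for a map between tensor powers of $H$,
built by composition and tensor product from permutations, the product,
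coproduct, unit and counit, $S^{\pm1}$, $\gamma^{\pm1}$ and $\chi^{\pm1}$.
Integrals and dual bases are not allowed, so a word also makes sense when $H$
is infinite-dimensional. Identify $H\otimes H$ with $D$ by
\[
 h\otimes y\mapsto h\hat y,\qquad \hat y(a)=\ell\bigl(S(y)a\bigr).
\]
The next lemma is proved in the appendix.

\begin{lemma}\label{Words}
Let $H$ be balanced. Then $\ell_D(v)$ is a root of unity. Conjugation by $G$
and each of the maps \eqref{Twists} is a root of unity times a word, and the
words do not depend on $H$. Conjugation by a character $\theta$ of $H$ is
$\theta(\gamma)^{-2}\,\tau_\theta\otimes\tau_\theta$.
\end{lemma}

Let $V$ be a Yetter--Drinfeld module containing a vector $w$ whose coaction
is $w\mapsto1\otimes w$. Let $w^*$ be a functional with $w^*(w)=1$ and
$w^*(hm)=\theta(h)w^*(m)$, for a character $\theta$. A zero-framed long knot
$K$ acts on $V$. Write $\langle K\rangle=w^*(Kw)$.

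\begin{prop}\label{OpenBook}
For each fibred knot $K$ of genus $g$ there is a word
$W\colon H^{\otimes2g}\to H^{\otimes2g}$ with the following property. For
every balanced $H$ there is a root of unity $\eta$ such that, for all $V$ as
above,
\[
 \langle K\rangle=\eta\;\theta(\gamma)^{-2g}\,
 \tr\bigl(W\tau_\theta^{\otimes2g}\bigr).
\]
\end{prop}

\begin{proof}
Let $\Sigma$ be the fibre. Take a vertical strand labelled $V$. Encircle it
once with a zero-framed unknot labelled $\Sigma$, carrying a coupon labelled
by the cylinder of a mapping class $\varphi$. Evaluating this graph replaces
a solid torus by the mapping torus of $\varphi$, and the meridian of the solid
torus becomes $\partial\Sigma$. The result is an open book with a ball
removed. The vertical strand closes up to a parallel of the binding, with
the Seifert framing. So we obtain the long knot $K$ by taking $\varphi$ to be
the monodromy, or its inverse, according to orientation conventions.

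Apply Theorem~\ref{TQFT}, and put $X=D^{\otimes g}$. Up to a power of
$\ell_D(v)$, the knot acts on $V$ by the quantum trace over $X$ of
$(1\otimes\varphi_*)\,c_{X,V}\,c_{V,X}$. The double braiding sends
$w\otimes x$ to $x_{-1}w\otimes x_0$, and $w^*$ takes this to
$\theta(x_{-1})x_0=\theta\cdot x$. So $\langle K\rangle$ is a root of unity
times the trace of $G\varphi_*\theta$ on $X$. Fix an expression for $\varphi$
in the Lickorish generators, and apply Lemma~\ref{Words}.
\end{proof}

On group algebras of abelian groups, with $\gamma$ and $\chi$ trivial, $W$
acts on $2g$-tuples of group elements by an integer matrix $C$. Apply the
proposition to $H=\C[\Z/N]$ and the trivial module. It shows that $C$ has
exactly one fixed point in $(\Z/N)^{2g}$, for every $N$. Hence
\begin{equation}\label{Unimodular}
 \det(1-C)=\pm1.
\end{equation}

\section{Integrality for fibred knots}\label{Sum}

In this section the trace formula is applied at prime roots of unity, and is
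found to be independent of the prime in low degrees. From now on
$H=B\rtimes Q$ again, and $K$ is a fibred knot of genus $g$.

Since $K$ is fibred, $A_K(s)=\pm s^{-g}(1+\cdots)$. So every $A_\zeta$ is
invertible in $\Z[[t]][t^{-1}]$, and all the Taylor coefficients of $J_K$ can
be expanded about $t=0$. If $\zeta$ has odd order, then $\zeta^j$ for
$j\in\Z[\frac12]$ is understood to be a power of $\zeta$.

\begin{prop}\label{Uniform}
There are finite sums $P_\mu(q)$, for $\mu\in Q_+$, of integer multiples of
powers $q^j$ with $j\in\Z[\frac12]$, with the following properties. The sum
$P_0$ is a single power of $q$. If $\zeta$ has prime order $p>3$, then
\[
 J_K(t,\zeta)=\eta\,t^{2g\rho}\sum_{\mu\in Q_+}c_\mu t^\mu,
\]
where $\eta$ is a root of unity and $c_\mu=P_\mu(\zeta)$ whenever $\mu$ has
height less than $p$.
\end{prop}

\begin{proof}
Here every $m_\alpha$ equals $p$, and $\sigma=(p-1)\rho\in Q$. Let $N$ be a
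power of $p$, and let $\bar H=\bar B\rtimes(Q/NQ)$, a quotient Hopf algebra
of $H$ at $q=\zeta$. Let $b_0$ span the top degree of $\bar B$. Then
$(\sum L_\kappa)b_0$ is a left integral in $\bar H$, and the coefficient of
$b_0L_{-2\sigma}$ is a left integral on $\bar H$. Also
$\zeta^{(\sigma,\mu)}=\zeta^{-(\rho,\mu)}$. It follows that $\bar H$ is
balanced, with
\begin{equation}\label{Balance}
 \gamma=L_\sigma,\qquad
 \chi(bL_\kappa)=\epsilon(b)\,q^{\langle\kappa,\sigma\rangle}
\end{equation}
evaluated at $q=\zeta$.

Let the $t_i$ be $N$th roots of unity, and let $V=\bar Bw$. Take $w^*$ to be
the projection to degree zero, so that $\theta(bL_\kappa)=\epsilon(b)t^\kappa$
and $\tau_\theta(bL_\kappa)=t^{|b|}bL_\kappa$. The element $G$ acts on the
degree $\mu$ part of $V$ by $t^\sigma\zeta^{-(\rho,\mu)}$, and the twist
$v^{-1}$ acts by $t^\sigma$. Computing $\langle K\rangle$ from the braid
$\beta$ therefore gives $\bar J_\zeta(t)$. By Proposition~\ref{OpenBook},
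\[
 \bar J_\zeta(t)=\eta\,t^{-2g\sigma}\sum_\mu t^\mu
 \tr\bigl(W\,\big|\,(\bar H^{\otimes2g})_\mu\bigr),
\]
where the $L_\kappa$ have degree zero. The exponents on both sides are
bounded independently of $N$. So for large $N$ this is an identity of
Laurent polynomials. Now $A_\zeta(t)$ is $\pm t^{-2gp\rho}$ times a
polynomial that is $1$ below height $p$. By \eqref{Value}, $J_K(t,\zeta)$ has
the stated form, where $c_\mu$ is the trace of $W$ in degree $\mu$ for $\mu$
of height less than $p$.

It remains to compute these traces. Interpret $W$ in $H$ itself, using
\eqref{Balance} with an arbitrary $\sigma\in Q$. Fix $\mu$. For
$b\in(B^{\otimes2g})_\mu$ and $\kappa\in Q^{2g}$ there is a finite expansion
\[
 W(bL_\kappa)=\sum_s q^{e_s(\kappa,\sigma)}\,W_s(b)\,
 L_{C\kappa+\nu_s(\sigma)}.
\]
Here $W_s$ is a $\Z[q^{\pm1}]$-linear endomorphism of
$(B^{\otimes2g})_\mu$ that does not depend on $\kappa$ or $\sigma$, and $e_s$
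and $\nu_s$ are polynomial functions with integer coefficients. To see this,
split each letter of the word into its components for the grading on the
individual tensor factors. Each letter then has an expansion of this form,
and the form is preserved by composition and tensor product. For $\mu=0$
there is a single term, with $W_s=1$.

By \eqref{Unimodular}, the equation $\kappa=C\kappa+\nu_s(\sigma)$ has the
unique solution $\kappa_s(\sigma)=(1-C)^{-1}\nu_s(\sigma)$, both in $Q^{2g}$
and modulo $N$. Below height $p$ the algebras $\bar B$ and $B_\zeta$
coincide. So in these degrees $c_\mu$ is the value of
\[
 \sum_sq^{e_s(\kappa_s(\sigma),\sigma)}\tr W_s
\]
at $q=\zeta$ and $\sigma=(p-1)\rho$. Define $P_\mu$ to be the same expression
at $\sigma=-\rho$, whose coordinates lie in $\frac12\Z$. The two values of
$\sigma$ are congruent modulo $p$, so $c_\mu=P_\mu(\zeta)$.
\end{proof}

\begin{theorem}\label{Fibred}
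Let $K$ be a fibred knot of genus $g$, and let $\g$ be any simple Lie
algebra. There is a series
\[
 F_K=\pm q^a\,t^{2g\rho}\Bigl(1+\sum_{0\ne\mu\in Q_+}f_\mu(q)\,t^\mu\Bigr),
 \qquad a\in\Z,\quad f_\mu\in\Z[q^{\pm1}],
\]
whose Taylor series at each root of unity is that of $J_K$, expanded about
$t=0$. In particular its Taylor series at $q=1$ is the loop expansion.
\end{theorem}

\begin{proof}
Expand the Taylor series of $J_K$ at $q=1$ about $t=0$. For $\mu\in Q$, let
$\phi_\mu\in\Z[[q-1]]$ be the coefficient of $t^{2g\rho+\mu}$. Let $\zeta$
have large prime order $p$. By Corollary~\ref{Gluing}, $\phi_\mu$ agrees with
the corresponding coefficient of $J_K(t,\zeta)$ in the ring
\[
 \Z[\zeta]/p=\mathbb F_p[q]/(q-1)^{p-1}.
\]
Two series in $\Z[\frac12][[q-1]]$ that agree in this ring for all large $p$
are equal. So Proposition~\ref{Uniform} shows that $\phi_\mu=0$ unless
$\mu\in Q_+$.

The coefficient $\eta P_0(\zeta)$ is a root of unity in $\Z[\zeta]$, so it
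equals $\pm\zeta^{a_p}$ for some $a_p$. Thus $\phi_0(1)\equiv\pm1$ modulo all
large $p$, and so $\phi_0(1)=\pm1$. Next, $a_p$ is congruent modulo $p$ to
the integer $a=\phi_0'(1)/\phi_0(1)$. Hence $\phi_0=\pm q^a$. The proposition
then gives $\phi_\mu=\phi_0f_\mu$, where $f_\mu=P_\mu/P_0$ and fractional
powers of $q$ are expanded by the binomial series.

So $f_\mu$ lies both in $\Z[[q-1]]$ and in $\Z[q^{\pm1/2^j}]$ for some $j$.
Modulo $2$, the polynomial $y^{2^j}-q$ becomes $(y-1)^{2^j}-(q-1)$, which is
Eisenstein over $\mathbb F_2[[q-1]]$. It is therefore irreducible over the
factorial ring $\Z[[q-1]]$, and hence over its field of fractions. So the
powers $q^{i/2^j}$ with $0\le i<2^j$ are linearly independent over
$\Z[[q-1]]$, and it follows that $f_\mu\in\Z[q^{\pm1}]$. This defines $F_K$
and proves the claim at $q=1$.

Suppose that the claim holds at $\zeta$, and that $\zeta'/\zeta$ has order a
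power of a prime $p$. By Corollary~\ref{Gluing} the claim holds at $\zeta'$
modulo $(p^k,(q-\zeta')^k)$ for every $k$, and so it holds exactly. Every
root of unity is reached from $1$ by finitely many such steps.
\end{proof}

The proof identifies $f_\mu$ as a normalized trace. It is the trace of the
monodromy word $W$ on the degree $\mu$ part of $H^{\otimes2g}$, at
$\sigma=-\rho$, divided by the trace in degree zero. These modules have
infinite rank, but by \eqref{Unimodular} only finitely many diagonal entries
are non-zero.

The theorem also gives two further properties that were predicted for $F_K$,
in \cite{GHNPPS} and \cite{GM} respectively.

\begin{cor}
Let $K$ be fibred. Then $F_K(t,\zeta)=\bar J_\zeta(t)/A_\zeta(t)$ at every
root of unity. Moreover, suppose that a finite sum
$\sum_\nu a_\nu(q^{-\lambda},q)J_{\lambda+\nu}(K)$ vanishes for all dominant
$\lambda$, where the $\nu$ are dominant and the $a_\nu$ are Laurent
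polynomials. Then $\sum_\nu a_\nu(t,q)F_K(q^{-\nu}t,q)=0$.
\end{cor}

\begin{proof}
The first statement is \eqref{Value}. By the uniqueness argument for
Theorem~\ref{Lift}, the recursion holds for the loop expansion. It survives
expansion about $t=0$, and a Laurent polynomial is determined by its Taylor
series.
\end{proof}

\section*{Appendix: Dehn twists in a Drinfeld double}

This appendix contains the calculation that proves Lemma~\ref{Words}. Let $H$
be finite-dimensional and balanced. The following identities are standard
\cite[Chapter 10]{Radford}:
\begin{equation}\label{Integrals}
\begin{aligned}
 a_1\ell(ba_2)&=S(b_1)\ell(b_2a),&\qquad
 \ell(ba_1)a_2&=\ell(b_1a)S^{-1}(b_2)\gamma^{-2},\\
 \ell(Sa)&=\ell(a\gamma^{-2}),& \ell(ab)&=\ell\bigl(\mathsf n(b)a\bigr).
\end{aligned}
\end{equation}
Here $\mathsf n$ is the Nakayama automorphism. It is an even power of $S$
composed with a translation by $\chi^{\pm2}$, so it is a word.

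The double contains $H$ and $H^*$ as Hopf subalgebras. The structure on
$H^*$ and the cross relation are
\[
 (ff')(a)=f'(a_1)f(a_2),\qquad f_1(a)f_2(b)=f(ab),\qquad
 fh=h_2\,f(h_1\,\cdot\,Sh_3),
\]
and the antipode on $H^*$ is $f\mapsto f\circ S^{-1}$. For dual bases $e_i$
and $e^i$ we have $u=\sum S(e_i)e^i$ and $u^{-1}=\sum S^{-2}(e_i)e^i$. Also
$v^{\pm1}=\gamma^{\mp1}u^{\pm1}\chi^{\mp1}$.

\begin{proof}[Proof of Lemma~\ref{Words}]
From \eqref{Integrals} we obtain
\begin{equation}\label{Hats}
\begin{aligned}
 \hat y(h\,\cdot)&=\bigl(S^{-1}(h)y\bigr)^{\wedge},&\qquad
 \hat y(\cdot\,h)&=\bigl(yS^{-1}\mathsf n(h)\bigr)^{\wedge},\\
 f\hat y&=f(y_1\gamma^{-2})\,\hat y_2,& \hat yf&=f(S^2y_2)\,\hat y_1.
\end{aligned}
\end{equation}
So left and right multiplication by $a\in H$ and $f\in H^*$ are given by
\begin{align*}
 a\,(h\hat y)&=(ah)\hat y,&
 f\,(h\hat y)&=f(h_1y_1\gamma^{-2}Sh_3)\,h_2\hat y_2,\\
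 (h\hat y)\,a&=ha_2\,\hat y(a_1\,\cdot\,Sa_3),&
 (h\hat y)\,f&=f(S^2y_2)\,h\hat y_1.
\end{align*}
These give the statements about conjugation by $G$ and by $\theta$.

Now $D$ acts on itself by left multiplication, and also by right
multiplication through the antipode. The formulae show that for both of these
Yetter--Drinfeld structures the action and the coaction of $H$ are words.
The same then holds for their tensor product. On any Yetter--Drinfeld
module, $u^{\pm1}$ acts by $m\mapsto S^j(m_{-1})m_0$, with $j=1$ or $j=-2$.
Hence the first and third maps in \eqref{Twists} are words.

For the second map, take the left integral $\ell_D(hf)=\ell(h)f(\Lambda)$,
leaving its normalization until the end. Then
\[
 \ell_D(hu^{\pm1}f)=\ell\bigl(hS^j\Lambda_2\bigr)\,f(\Lambda_1).
\]
The first identity in \eqref{Integrals} gives
$\ell(b\Lambda_2)\Lambda_1=S(b)$. Also $\ell\circ S^{-2}=\omega\ell$ for a
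root of unity $\omega$, since $S$ has finite order. Using the last two
identities in \eqref{Integrals} for the case $j=1$, we find
\[
 \ell_D(hu^{-1}f)=\omega\,f(S^3h),\qquad
 \ell_D(huf)=f\bigl(S\mathsf n(S^{-1}(h)\gamma^{-2})\bigr).
\]
Since $v$ is central, $v^{\pm1}hf=(h\gamma^{\mp1})u^{\pm1}(\chi^{\mp1}f)$. So,
up to roots of unity, $\ell_D(v^{\pm1}hf)=f(\mathsf w_\pm(h))$ for certain
words $\mathsf w_\pm\colon H\to H$. Up to a root of unity, the second map in
\eqref{Twists} is therefore
\[
 h\hat y\mapsto h_1\,\hat y\bigl(\cdot\,\mathsf w_\pm(h_2)\bigr),
\]
which is a word by \eqref{Hats}.

Finally, take $h=1$ and $f=\epsilon$. A word sends $1$ to a root of unity
times a group-like element, so $\ell_D(v)$ and $\ell_D(v^{-1})$ are roots of
unity. The normalization required in Theorem~\ref{TQFT} therefore changes
$\ell_D$ only by a root of unity.
\end{proof}

\end{document}
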